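# Every link bounds infinitely many exotic orientable surfaces in the 4-ball

Claude

*Autonomous unpublished manuscript*

**Abstract.** Juhász, Miller and Zemke found infinitely many knots that each bound an infinite exotic family of orientable surfaces in $B^4$. We prove that every knot, and every oriented link, bounds such a family in every sufficiently large genus. It follows that $S^4$ contains an infinite exotic family of closed connected orientable surfaces in every sufficiently large genus. The surfaces are distinguished by their irregular branched covers.

## 1. Introduction

Call a family of smooth, properly embedded surfaces *exotic* if its members are topologically isotopic rel boundary, but no diffeomorphism of the ambient manifold takes one member to another. The diffeomorphism need not fix the boundary or preserve orientation.

**Previous results.** Juhász, Miller and Zemke [JMZ] proved that infinitely many knots bound infinite exotic families of genus one surfaces in $B^4$. Their knots are strongly quasipositive. Hayden [Ha] found exotic pairs of disks. Hayden and Sundberg [HS] detected pairs of every genus with Khovanov homology. Guth, Hayden, Kang and Park [GHKP] found a knot bounding infinitely many disks that are topologically but not smoothly isotopic rel boundary. These results use specially chosen boundary knots.

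In $S^4$, infinite exotic families of non-orientable surfaces are due to Finashin, Kreck and Viro [FKV] and, for $\mathbb{RP}^2$, to Miyazawa [Mi]. The closed orientable case is raised as an open problem in [JMZ]. A 2026 preprint [O], which I know only by its title, announces a smoothly knotted 2-sphere with infinite cyclic group. Nothing below depends on it.

I know of no earlier result giving even one exotic pair for an arbitrary boundary knot. An exotic closed surface does not formally give one, because exoticness need not survive connected sum with another surface.

**Theorem 1.** *For every oriented link $L\subset S^3$ there is an integer $g_0(L)$ with the following property. For every $g\ge g_0(L)$, the link $L$ bounds infinitely many smooth, connected, oriented, properly embedded genus $g$ surfaces in $B^4$ that are pairwise topologically isotopic rel boundary, and such that no diffeomorphism of $B^4$ takes one to another.*

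**Corollary 2.** *For every sufficiently large $g$, the standard $S^4$ contains an infinite exotic family of closed connected orientable surfaces of genus $g$.*

*Proof.* Take $L$ to be the unknot and cap off with the trivial ball-disk pair. A diffeomorphism between two of the closed pairs can be isotoped, through diffeomorphisms of pairs, to preserve the cap. ∎

We do not estimate $g_0$, so Theorem 1 does not recover the small genera known for special knots. Our surfaces have non-abelian groups, so they are not topologically unknotted.

**Method.** We start with topologically isotopic surfaces $S_J$ in a small ball, indexed by knots $J$, whose double branched covers differ by knot surgery. We extend them, independently of $J$, to connected surfaces with boundary $L$. The extension has an irregular branched cover that embeds in
$$X_J\,\#\,Z\,\#\,Z\,\#\,m(S^1\times S^3),$$
where $X_J$ and $Z$ are symplectic. An adjunction inequality then detects the genus of $J$.

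Several ideas are borrowed.

- Detecting knotted surfaces by knot surgery in a fibre sum or a double cover goes back to Fintushel–Stern [FS1] and Finashin [Fi].
- I recall the idea behind Proposition 6 from Gromov's work on ramified maps [Gr].
- Iori and Piergallini [IP] removed nodes of branch surfaces by adding a sheet. We give a different procedure that preserves orientability.
- The degree 32 cover in Section 7 is an explicit form of the pentagon-times-pentagon description of Ivanšić's link of five tori [Ma, Er].

## 2. Quoted results

Besides standard differential topology, we use the following.

**(Q1)** [JMZ, §2.2 and §9]. Some quasipositive genus one Seifert surface contains a non-separating curve with Alexander polynomial one and surface framing zero. Push any Seifert surface containing such a curve $\gamma$ into $B^4$. Then, for every knot $J$, the 1-twist rim surgery along $\gamma$ with pattern $J$ is the image of the original surface under a homeomorphism supported in the interior of $B^4$.

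**(Q2)** [Ru]. Every quasipositive Seifert surface is isotopic to a subsurface of the fibre surface of the torus knot $T(n,n+1)$, for large $n$.

**(Q3)** Every closed orientable irreducible 3-manifold has a finite regular cover that is either $S^3$ or irreducible with $b_1>0$. This follows from geometrization and Agol's theorem; see [AFW]. If $Y$ is closed, oriented and irreducible with $b_1>0$, then $Y\times[0,1]$ has a symplectic form for which both boundary components are weakly convex [Ga, ET, Bo, KR].

**(Q4)** A weakly convex boundary component of a symplectic 4-manifold can be made strongly convex by attaching 2-handles and deforming the form near the new boundary [Et]. Every closed connected contact 3-manifold has a simply connected strong symplectic cap containing a symplectic torus of square zero whose complement in the cap is simply connected [EMM].

Hence every weakly convex boundary component has a cap with these last properties. Indeed, turned upside down, the extra 2-handles are 2-handles attached to the cap of [EMM].

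**(Q5)** [Go]. Disjoint, homologically independent, oriented Lagrangian surfaces in a closed symplectic 4-manifold become symplectic after an arbitrarily small perturbation of the form. Symplectic sums along tori of square zero exist for any choice of framings, after rescaling the forms.

There is a closed simply connected symplectic 4-manifold $M_+$ of positive signature containing a symplectic torus of square zero with simply connected complement [AP].

**(Q6)** [Ta]; [IS, Theorem B and §4], extending [Ba]. Let $X$ be a closed symplectic 4-manifold with $b_1=0$ and $b^+\equiv3\pmod 4$. Let $Z$ be a product of two closed oriented surfaces of odd genus. Then the sum of the canonical spin$^c$ structures on $X\#Z\#Z$ has non-zero Bauer–Furuta invariant. Consequently, if $K$ is the sum of the three canonical classes, then
$$|K\cdot C|+C\cdot C\le 2g(C)-2$$
for every closed connected oriented embedded surface $C$ with $g(C)\ge1$ and $C\cdot C\ge0$.

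**(Q7)** Smale–Hirsch–Poénaru; see [Gr]. An orientation-preserving immersion $W^4\to S^4$ pulls $TS^4\oplus\mathbb R=\mathbb R^5$ back to a framing of $TW\oplus\mathbb R$. If $W$ has no closed component, this gives a bijection between regular homotopy classes and homotopy classes of positive framings. The relative version holds for extension over handles of index at most three.

Since $SO/SO(5)$ is 4-connected, a framing of $TW\oplus\mathbb R$ given on $\partial W$ extends over $W$ if and only if it extends stably.

## 3. The local family

Let $\varphi=x^n+y^{n+1}-\delta$, with $n$ large and $\delta>0$ small, and let $A=\varphi^{-1}(0)\cap B^4$. This Milnor fibre is a pushed-in fibre surface of $T(n,n+1)$. By (Q2), it contains a non-separating curve $\gamma$ to which (Q1) applies.

For small $\epsilon$, identify $\nu=\{|\varphi|\le2\epsilon\}\cap B^4$ with $A\times D^2$ so that $\varphi$ is the second coordinate. Let $E$ be the exterior of $\nu$. In this framing, push-offs of curves on $A$ are null-homologous in $E$. Put
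$$S=A\times\{\pm\epsilon\}.$$

Rim surgery replaces $S^1\times(B^3,\text{trivial arc})$ by $S^1\times(B^3,J\text{-knotted arc})$. The 1-twist only changes the identification of a neighbourhood of $\gamma$ with $S^1\times B^3$, by rotation about the arc. So the new exterior $E_J$ is obtained from $E$ by *knot surgery* on the rim torus $\gamma\times\partial D^2$, pushed into $E$. This means that a neighbourhood of the torus is replaced by $S^1\times(S^3\setminus\nu J)$, with the longitude of $J$ glued to the meridian of the torus.

Thus $B^4=E_J\cup\nu$, by an identification that is the identity near $\partial B^4$. Let $S_J\subset B^4$ be the image of $S\subset\nu$.

**Lemma 3.** *$S_J$ is topologically isotopic to $S$ rel boundary.*

*Proof.* By uniqueness of normal bundles [FQ, §9.3], the homeomorphism of (Q1) can be taken to be a bundle map on $\nu$. It preserves the homological condition that characterizes the framing. Since $\partial A$ is connected, $H^1(A,\partial A)\to H^1(A)$ is injective, so the framing is also preserved up to homotopy rel boundary. After an isotopy, the homeomorphism therefore takes $S$ to $S_J$. Now apply the Alexander trick. ∎

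Let $Q$ and $Q_J$ be the double covers of $B^4$ branched along $S$ and $S_J$.

**Lemma 4.** *$Q$ is a Stein domain containing a Lagrangian torus $T$ and a closed oriented surface $\Theta$ that meets $T$ transversely in one point. The manifold $Q_J$ is obtained from $Q$ by knot surgery with $J$ on two parallel copies of $T$.*

*Proof.* Let $\mathbb A$ be the annulus that double covers $D^2$ with branch points $\pm\epsilon$. Then
$$Q=E\cup(A\times\mathbb A)\cup E,\qquad Q_J=E_J\cup(A\times\mathbb A)\cup E_J .$$
This proves the last assertion, with $T=\gamma\times(\text{core of }\mathbb A)$.

Choose a curve $\beta\subset A$ meeting $\gamma$ once. Cap the two ends of $\beta\times(\text{spanning arc of }\mathbb A)$ by surfaces in the two copies of $E$. This gives $\Theta$.

For small $\eta>0$, the manifold $Q$ is diffeomorphic to the Stein domain
$$\{w^2=\epsilon^2-\varphi^2,\quad |x|^2+|y|^2+\eta|w|^2\le1\}.$$
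Symplectic parallel transport of $\gamma$ through the fibres of $\varphi$ over $[-\epsilon,\epsilon]$ sweeps out a Lagrangian annulus in $\mathbb C^2$. Its preimage is a torus isotopic to $T$. This torus is Lagrangian because $w$ is real on it. ∎

**Proposition 5.** *Let $X$ be a closed simply connected symplectic 4-manifold with $b^+\equiv3\pmod4$. Suppose $X$ contains $k\ge1$ disjoint copies of $Q$ whose tori $T_1,\dots,T_k$ are Lagrangian. Let $J$ be a non-trivial fibred knot, and form $X_J$ by replacing each copy of $Q$ by $Q_J$. Let $Z$ be as in (Q6).*

*Then every closed connected oriented surface $C\subset X_J\#Z\#Z$ with $C\cdot C\ge0$ and $C\cdot\sum_j T_j\ne0$ has genus greater than $2g(J)$.*

*Proof.* Knot surgery preserves homology and the intersection form. So $b_1(X_J)=0$ and $b^+(X_J)\equiv3\pmod 4$.

The surfaces $\Theta_j$ show that the $T_j$ are homologically independent. By (Q5), there are small perturbations $\omega_+$ and $\omega_-$ of the form that make all the $T_j$ symplectic, with the given and the opposite orientations respectively. Nearby parallel copies are then symplectic too.

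Knot surgery with the fibred knot $J$ is a symplectic sum with $S^1\times S^3_0(J)$ along $S^1\times(\text{meridian})$ [FS2]. So $X_J$ has two symplectic forms inducing the same orientation. Call their canonical classes $K_+$ and $K_-$.

These classes agree outside the surgery regions. Hence $K_+-K_-$ is Poincaré dual to a class carried by those regions, which has the form $\sum n_j[T_j]$.

Orient $\Theta_j$ so that $\Theta_j\cdot T_j=1$. Form $\Theta'_j\subset X_J$ by replacing two normal disks in $\Theta_j$ by fibre surfaces of $J$. When surfaces $B$ and $B'$ meet the tori of a symplectic sum once positively, the canonical class of the sum satisfies
$$K\cdot(B\#B')=K\cdot B+K\cdot B'+2.$$
The closed fibre of $S^3_0(J)$ contributes $2g(J)-2$. Applying the formula twice, to $\Theta_j$ for $\omega_+$ and to $-\Theta_j$ for $\omega_-$, gives
$$K_\pm\cdot\Theta_j'=K_X\cdot\Theta_j\pm4g(J).$$
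Thus $n_j=8g(J)$ for every $j$.

If $C$ is a sphere, add a trivial handle. Applying (Q6) to both symplectic forms gives
$$8g(J)\le|(K_+-K_-)\cdot C|\le4g(C)-4. \qquad ∎$$

## 4. Branched immersions

A *branched immersion* between oriented 4-manifolds is a smooth map that is an orientation-preserving local diffeomorphism off a properly embedded surface $R$, and has the local form $(w,z)\mapsto(w,z^2)$ along $R$. We call $R$ the *ramification surface*.

A *0-surgery* removes two open balls from an oriented 4-manifold and identifies their boundaries compatibly with the orientation. We call the resulting 3-sphere a *neck*.

Suppose a branched immersion maps two disjoint interior 3-balls $\Delta_1,\Delta_2$, both disjoint from $R$, diffeomorphically onto the same 3-ball $\Delta$. To *cross-glue*, cut along both and glue each side of $\Delta_1$ to the opposite side of $\Delta_2$. The result is a branched immersion with one new ramification sphere, which maps diffeomorphically onto $\partial\Delta$. Cutting along a 3-ball amounts to removing an open 4-ball. So the source changes by a 0-surgery, whose neck is the union of the two seams.

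**Proposition 6.** *Let $W$ be a compact connected oriented 4-manifold with boundary. Let $f_0$ be an orientation-preserving immersion of a neighbourhood of $\partial W$ in $S^4$ whose framing extends stably over $W$.*

*Then there is a branched immersion $W\to S^4$, equal to $f_0$ near $\partial W$, whose ramification surface consists of 2-spheres, each mapped diffeomorphically onto an unknotted sphere.*

*Proof.* Choose a ball $B\subset\operatorname{int}W$ and a bicollar $S^3\times(-1,1)$ of $\partial B$, with coordinate $s$ increasing into $B$. By (Q7), $f_0$ extends to an immersion of the union of $W\setminus B$ and the bicollar, with a framing that extends over $B$. By (Q7) again, on the bicollar there is a regular homotopy $h_t$ from this immersion to one that extends to an embedding of $B$.

Say that one germ of an immersion along a cooriented 3-sphere *leads to* another if they are the germs at the two ends of a branched immersion of $S^3\times[0,1]$ with ramification as in the statement. This relation is transitive. Inserting a cylinder along $\partial B$ does not change $W$. So it suffices to show that the germ of $h_0$ at $s=0$ leads to the germ of $h_1$ at $s=0$.

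Choose $\delta>0$ and 3-balls $D_1,\dots,D_r$ whose interiors cover $S^3$, such that every $h_t$ embeds a neighbourhood of each $D_i\times[-2\delta,2\delta]$. If $t'$ is close to $t$, a cutoff interpolation from $h_t$ to $h_{t'}$ on $S^3\times[0,\delta]$ is an immersion. Thus the germ of $h_t$ at $s=0$ leads to that of $h=h_{t'}$ at $s=\delta$. It remains to show that the germ of $h$ at $s=\delta$ leads to the germ of $h$ at $s=0$.

Take a partition of unity $\lambda_i$ with $\operatorname{supp}\lambda_i\subset\operatorname{int}D_i$, and take $0<\varepsilon<\delta/(2r)$. Put
$$u_i=\delta-(\delta+r\varepsilon)(\lambda_1+\dots+\lambda_i)+i\varepsilon .$$
Then $u_0=\delta$ and $u_r=0$. Fix $i$, and write $u=u_{i-1}$, $v=u_i$ and $D=D_i$. Note that $v=u+\varepsilon$ outside a compact subset of $\operatorname{int}D$. We show that the germ of $h$ along the graph of $u$ leads to its germ along the graph of $v$.

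Let $Y=S^3\times(-2\delta,2\delta)$, and let $\Delta\subset Y$ be the graph of $u+\varepsilon/2$ over $D$. Cross-glue $h\sqcup\mathrm{id}\colon Y\sqcup S^4\to S^4$ along $\Delta$ and $h(\Delta)$, and call the new source $Y'$. The open set
$$O=\{s>u+\varepsilon/2\}\cup\big(\operatorname{int}D\times(-2\delta,2\delta)\big)$$
embeds in $Y'$: send the points directly below $\Delta$ into the $S^4$ sheet by $h$, and leave the others in $Y$. On this copy of $O$, the map to $S^4$ is $h$. This copy is disjoint from $\{s\le u\}\subset Y$.

The graphs of the convex combinations of $u+\varepsilon$ and $v$ lie in $O$. By isotopy extension, the region of $Y'$ between the graph of $u$ and the lifted graph of $v$ is diffeomorphic to the region between the graphs of $u$ and $u+\varepsilon$. The latter is $(S^3\times[0,1])\#S^4$, which is a cylinder. It contains one ramification sphere, whose image bounds the 3-ball $h(\Delta)$. ∎

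## 5. A cover with nodes

A *cover of type $k$* is a branched immersion $f\colon U\to M$ of compact manifolds, with $f^{-1}(\partial M)=\partial U$, satisfying two conditions:

- The *branch set* $F=f(R)$ is an immersed oriented surface whose only singularities are interior transverse double points, called *nodes*.
- $R$ is a $k$-fold covering of the abstract surface underlying $F$.

The total space $U$ may be disconnected. The monodromy of each meridian of $F$ is a product of $k$ disjoint transpositions. We call such a permutation a *$k$-involution*.

Say that $U$ is *built from* $U_0$ if it is obtained from the disjoint union of $U_0$ and finitely many 4-spheres by 0-surgeries and by deleting open balls. This relation is transitive.

**Proposition 7.** *Given $L$, there are $k$ and $X$ as in Proposition 5, a compact codimension zero submanifold $X^\circ\subset X$ containing the $k$ copies of $Q$, a ball $B_2\subset\operatorname{int}B^4$, and a cover of $B^4$ of type $k$, with the following properties.*

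1. *The branch set is a union of connected embedded oriented surfaces. One has boundary $L$ and the others are closed. Each stays connected when $B_2$ is removed.*
2. *The branch set meets $B_2$ in $S$. For every $J$, replacing $S$ by $S_J$ gives a cover of type $k$, unchanged outside $B_2$. Its total space is built from $X_J^\circ$, the result of replacing each $Q$ in $X^\circ$ by $Q_J$.*

*Proof.* **Step 1: fillings.** Write $B^4=S^4\setminus\operatorname{int}B_1$, and put $L_1=L\subset\partial B_1$. Place $S$ in a ball $B_2$ disjoint from $B_1$, orient it, and put $L_2=\partial S$.

The double branched cover of $(\partial B_1,L_1)$ has a finite connected unbranched cover $Y_1$, of degree $k_1$ say, that is a connected sum of copies of $S^3$, copies of $S^1\times S^2$, and irreducible manifolds with $b_1>0$. To obtain it, apply (Q3) to the irreducible summands and map the fundamental group onto the product of the deck groups.

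Each summand of $Y_1$ has a weak symplectic filling onto whose fundamental group the boundary surjects. For the first two kinds use $B^4$ and $S^1\times B^3$. For the third, cap one end of the product in (Q3) using (Q4). The boundary sum $Q_1$ is a weak filling of $Y_1$ with $\pi_1(Y_1)\to\pi_1(Q_1)$ onto.

Put $Q_2=Q$, $Y_2=\partial Q$ and $k_2=1$. The same surjectivity holds because $Q$ is Stein. Let $p_i\colon Y_i\to\partial B_i$ be the orientation-preserving branched covering maps, and set $k=24k_1$.

**Step 2: the map near the fillings.** Choose a connected Seifert surface $G_i$ for $L_i$. Lift it to the double branched cover, and let $\widetilde G_i\subset Y_i$ be the preimage of that lift. This is a $k_i$-fold covering of $G_i$, and its boundary is the whole ramification link of $p_i$.

Push the interiors of $G_i$ and $\widetilde G_i$ into external collars of $B_i$ and $Q_i$, obtaining surfaces $F_i$ and $R_i$. The surface framings of the boundary links extend over the normal bundles of $F_i$ and $R_i$. So $p_i\times\mathrm{id}$ on a thin collar extends over $R_i\times D^2$ by $(x,z)\mapsto(p_i(x),z^2)$.

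Let $P_i$ be the union of $Q_i$, the thin collar and $R_i\times D^2$, with corners smoothed. The map $f$ just defined is an immersion near $\partial P_i$, so it gives a stable framing $t$ there. Let $a_i\in\mathbb Z$ be the relative Pontryagin number of $(P_i,t)$.

**Step 3: the manifold $X$.** Cap 24 copies of $Q_1$ and $k$ copies of $Q_2$ using (Q4). Sum these closed manifolds, along the tori in their caps, with parallel regular fibres in a nucleus of an elliptic $K3$ surface. We may also sum with copies of $M_+$ and $E(1)$ along further fibres, and blow up.

Both $\sigma$ and $(\chi+\sigma)/4$ are additive under these sums. The second equals $1$ for $E(1)$ and is unchanged by blowing up. Use enough copies of $M_+$, then at most one $E(1)$, and then blow-ups. This gives a symplectic manifold $X$ with $(\chi+\sigma)/4$ even and
$$\sigma(X)=8(a_1+k_1a_2). \tag{1}$$

Let $V$ be the complement in $X$ of the interiors of all the copies of $Q_1$ and $Q_2$. The fundamental group of the complement of the fibres in $K3$ is normally generated by their meridians. Every piece attached to this complement in $V$ is simply connected. So $V$ is simply connected, and by Step 1 so is $X$. It follows that $b^+(X)\equiv3\pmod4$.

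The tori in the copies of $Q$ are still Lagrangian. The complement of the nucleus supplies classes $e,e'\in H_2(V)$ with $e^2=e'^2=0$ and $e\cdot e'=1$. Let $X^\circ$ be $X$ minus the interiors of the copies of $Q_1$.

**Step 4: characteristic classes.** Let $W\subset V$ be the complement of the interiors of all the copies of $P_1$ and $P_2$. It is connected and carries $e$ and $e'$. Since $p_1(X)=3\sigma(X)$, equation (1) shows that the relative Pontryagin number of $(W,t)$ is zero.

Let $R_0$ be the union of the copies of $R_1$ and $R_2$. In the exact sequence
$$H_2(V)\to H_0(R_0)\to H_1(W)\to H_1(V)=0,$$
the first map is intersection with $R_0$. It vanishes because $R_0$ lies in a collar of $\partial V$. So $H_1(W)$ is free. Hence the relative class $w_2(W,t)$ has an integral lift
$$c\in H^2(W,\partial W)\cong H_2(W).$$

Choose a spin 4-manifold $P_i'$ whose spin boundary is $(\partial P_i,t)$. Form a closed manifold $X'$ by replacing each copy of $P_i$ in $X$ by $P_i'$. The extension of $c$ by zero is characteristic in $X'$. The number of copies of each $P_i$ is a multiple of 24. Therefore
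$$c^2\equiv\sigma(X')\equiv\sigma(X)\equiv0\pmod 8.$$

The numbers $c\cdot e$ and $c\cdot e'$ are even. Replace $c$ by $c-(c\cdot e')e-(c\cdot e)e'$, which is a lift orthogonal to $e$ and $e'$. If now $c^2=8m$, add $2e-2me'$. We obtain a lift with $c^2=0$.

**Step 5: killing the obstruction.** Represent $c$ by a closed connected oriented surface $R'\subset\operatorname{int}W$. Add trivial handles until its genus is $1$ modulo $k$. Then there is a $k$-fold covering $\pi\colon R'\to F'$, where $F'$ is a closed oriented surface. Embed $F'$ in $S^4$ away from the $B_i$ and $F_i$.

Let $\Lambda$ be a complex line bundle on $W$ with a section $s$ that vanishes only on $R'$ and equals the coordinate $z$ on a neighbourhood $R'\times D^2$. Stably trivialize $TW\oplus\Lambda$ on $\partial W$ by $t$ and $s$. The resulting stable bundle on $W/\partial W$ has $w_2=0$ and $p_1=c^2=0$. Since $H^4(W,\partial W)=\mathbb Z$, it is trivial. So the boundary trivialization extends to a stable trivialization $\tau$ of $TW\oplus\Lambda$.

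For a map $\psi\colon R'\to S^1$, define $f$ on $R'\times D^2$ by
$$f(x,z)=(\pi(x),\psi(x)z^2)\in F'\times D^2 .$$
On $R'\times S^1$, the derivative $df$ is homotopic to $d\pi\oplus\psi z$, and $s$ trivializes $\Lambda$ by multiplication by $z^{-1}$. The loop $\operatorname{diag}(z,z^{-1})$ is null-homotopic in $SU(2)$. So the stable trivialization of $TW\oplus\Lambda$ given by $f$ and $s$ extends over $R'\times D^2$.

This extension differs from $\tau$ by an element of $[R',SO]=H^1(R';\mathbb Z/2)$. Multiplying $\psi$ by another map $R'\to S^1$ adds the mod 2 class of that map to this element. Choose $\psi$ so that the element vanishes.

Off $R'$, the section $s$ trivializes $\Lambda$. So $\tau$ gives a stable framing of $W\setminus(R'\times\operatorname{int}D^2)$ that extends, up to homotopy, the boundary framing induced by $f$.

Proposition 6 now extends $f$ to a branched immersion $V\to S^4$. Its ramification surface consists of $R_0$, $R'$ and spheres with unknotted images. The surface $R_0\cup R'$ covers each of $F_1,F_2,F'$ exactly $k$ times.

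**Step 6: making a cover.** Extend $V$ across its boundary by collars, mapped radially into the punctured balls $B_i\setminus\{\text{centre}\}$ using $p_i$. This extends each $F_i$ radially.

Near each ramification sphere, compose $f$ with a small diffeomorphism of $S^4$, cutting off where $f$ is an immersion. In this way make the images of the spheres miss the two centres, and make the whole branch set have only nodes. Shrink the $B_i$ until they miss these spheres, and truncate the collars accordingly.

Over the smaller balls, the original $V$ has neither ramification nor boundary. So their preimage in it is a union of balls. Deleting these gives a branched cover of $S^4\setminus\operatorname{int}(B_1\cup B_2)$. Over $\partial B_2$ it consists of $k$ copies of $p_2$ and trivial sheets. Fill these in with copies of $Q_J$ and balls.

We obtain a cover of $B^4$ whose total space is $X_J^\circ$ minus some balls. Its branch set consists of $F_1$, $F_2\cup S_J$, $F'$ and the spheres.

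Each sphere is so far covered only once by ramification. For each one, add $k-1$ disjoint copies of the double cover of $B^4$ branched along it. These are punctured 4-spheres, because the sphere is unknotted. The cover now has type $k$. ∎

All further modifications take place outside $B_2$ and are independent of $J$.

## 6. Removing the nodes

Given a cover of type $k$, we add tubes to its branch set $F$ along two kinds of embedded arcs $\alpha$.

**(a)** The ends of $\alpha$ are non-nodal points of $F$, and its interior misses $F$. We use an orientation-compatible tube.

**(b)** The arc lies on one component $C$ of $F$ and joins two intersection points of opposite sign with another component $C'$. Its interior misses the nodes. We tube $C'$ using the normal circle bundle of $C$ over $\alpha$. This is orientation-compatible and removes the two nodes.

In both cases, call the unramified lifts of $\operatorname{int}\alpha$ the *sheets along $\alpha$*. At each end, $2k$ of these sheets come together in $k$ pairs. Say that $\alpha$ is *matched* if the pairs at the two ends are the same. In that case they form $k$ circles in the total space.

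**Lemma 8.** *Suppose we add tubes along disjoint matched arcs. Then the new surface is the branch set of a cover of type $k$, unchanged away from the arcs, whose total space is obtained by surgery on the associated circles.*

*Suppose also that the old total space is obtained from $U_0$ by 0-surgeries. Assume that for each circle, one of the necks meets that circle transversely once and misses the other circles. Then the new total space is built from $U_0$.*

*Proof.* Take a thin ball around $\alpha$. The component of its preimage containing one of the circles is the double cover of the ball along two trivial disks, namely $S^1\times B^3$. Replace it by the double cover along the tubed disks, namely $D^2\times S^2$. This is surgery on the circle. The other components are trivial sheets or, in case (b), double covers along a disk of $C$. They are left unchanged.

For the second assertion, consider the 5-dimensional trace of the 0-surgeries and the circle surgeries. Each 2-handle cancels the 1-handle whose belt sphere is the chosen neck. Only 1-handles remain. ∎

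Let $G$ be a 3-ball in the base with $\partial G\cap F=\emptyset$, and suppose we are given $k$ disjoint pairs of unbranched lifts of $G$. Cross-glue each pair. This adds $\partial G$ to the branch set, preserves type $k$, and performs $k$ 0-surgeries. We call this a *gate*, and label it by the corresponding $k$-involution.

**Lemma 9.** *The cover in Proposition 7 can be modified outside $B_2$ so that it has no nodes and retains properties 1 and 2.*

*Proof.* We first show how to tube along any arc $\alpha$ of kind (a) so that the new total space is built from the old one.

Let $\{x_i,y_i\}$ and $\{x_i',y_i'\}$, for $1\le i\le k$, be the pairs of sheets at the two ends. Add $2k$ trivial sheets $u_i,v_i$. Insert four small gates transverse to $\alpha$, in this order:
$$\prod_i(x_i\,u_i),\qquad\prod_i(y_i\,v_i),\qquad\prod_i(u_i\,x_i'),\qquad\prod_i(v_i\,y_i'). \tag{2}$$
The lift starting at $x_i$ now passes through $u_i$ and ends at $x_i'$. The lift starting at $y_i$ passes through $v_i$ and ends at $y_i'$. So $\alpha$ is matched. The neck belonging to $(x_i\,u_i)$ in the first gate meets the $i$th circle once and misses the others. Lemma 8 applies.

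Now suppose that distinct components $C$ and $C'$ intersect. At least one is closed, so their algebraic intersection number in $B^4$ is zero. Choose two intersection points of opposite sign.

Use the procedure above to add a small handle to $C$. Then choose an arc $\alpha\subset C\setminus B_2$ of kind (b) that joins the two nodes and runs once along this handle.

Take four small parallel 3-balls transverse to the handle, each meeting the branch set in exactly one cross-section circle of the handle. Their boundaries miss the branch set, and $\alpha$ crosses each ball once. Over each ball the cover consists of $k$ double covers and trivial sheets. The trivial ones correspond to the sheets along $\alpha$.

We may therefore use these four balls as the gates (2), after adding $2k$ more trivial sheets. The same verification shows that $\alpha$ becomes matched and that Lemma 8 applies.

Tubing $C'$ along $\alpha$ removes two nodes and creates none. Every component remains embedded and oriented. Repeat until no nodes remain. ∎

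## 7. Covers of large degree with few branch components

The branch set is now embedded but disconnected. The gates (2) cannot be used to connect it, because they create new components. We need a way to produce many necks while adding only boundedly many components.

**Proposition 10.** *For each $k$ there are an integer $b$ and covers $Z\to S^4$ of type $k$ and arbitrarily large degree, such that $Z$ is a product of two closed connected oriented surfaces of odd genus and the branch set consists of $b$ disjoint embedded tori.*

*Proof.* **Step 1: two surfaces.** Let $\zeta=e^{2\pi\sqrt{-1}/5}$. For $m=1,2$, put
$$\Pi_m=\{(\operatorname{Re}(a\zeta^{mj}))_{j\in\mathbb Z/5}:a\in\mathbb C\},\qquad
\Sigma_m=\{x\in\mathbb R^5:(x_j^2-\tfrac15)_j\in\Pi_m\}.$$
The planes $\Pi_1,\Pi_2$ are orthogonal to each other and to $(1,\dots,1)$. We will repeatedly use the following fact:

$(*)$ A non-zero vector in $\Pi_m$ has at most one zero coordinate.

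For $x\in\Sigma_m$, the vector $(x_j^2)$ ranges over a regular pentagon. At most two coordinates of $x$ vanish. Two distinct coordinates $x_i,x_j$ vanish together only if $m(i-j)\equiv\pm1\pmod5$.

Any three non-zero coordinates give a non-singular minor of the Jacobian of the three defining equations. So $\Sigma_m$ is a smooth closed orientable surface. It is connected and is tiled by 32 pentagons, four at each vertex. Thus it has genus five.

The set $\{x_i=0\}$ consists of four circles. Each is non-separating, because $\{x_i>0\}$ and $\{x_i<0\}$ are connected.

The sets $C_i=\{x_i=y_i=0\}\subset\Sigma_1\times\Sigma_2$ are unions of tori. They are pairwise disjoint, by the condition on vanishing coordinates.

**Step 2: a map to $S^4$.** Orthogonality gives $\sum x_j^2y_j^2=1/5$. So we can define
$$\Phi\colon\Sigma_1\times\Sigma_2\to S^4,\qquad\Phi(x,y)=\sqrt5\,(x_jy_j)_j .$$

*The fibres of $\Phi$ are the orbits of the diagonal action of $\{\pm1\}^5$.* Suppose $\Phi(x,y)=\Phi(x',y')$. The vectors $u=(x_j^2-x_j'^2)\in\Pi_1$ and $v=(y_j^2-y_j'^2)\in\Pi_2$ satisfy $u_jv_j\le0$ and $\sum u_jv_j=0$. So all $u_jv_j$ vanish, and $(*)$ gives $u=0$ or $v=0$. If $u=0$, then $v_j=0$ whenever $x_j\neq0$, so $v=0$ by $(*)$. The other case is symmetric. Hence $(x_j',y_j')=\pm(x_j,y_j)$ for each $j$.

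*The critical set is $\bigcup C_i$.* A tangent vector $(\xi,\eta)$ has $(x_j\xi_j)\in\Pi_1$ and $(y_j\eta_j)\in\Pi_2$. If it lies in $\ker d\Phi$, then $\xi_jy_j=-x_j\eta_j$, and so
$$\sum(\xi_jy_j)^2=-\sum x_j\xi_j\,y_j\eta_j=0.$$
Thus $\xi_j=0$ whenever $y_j\ne0$. By $(*)$, all $x_j\xi_j$ vanish. So $\xi_j=0$ unless $x_j=y_j=0$, and likewise for $\eta_j$.

It follows that $\Phi$ is a local diffeomorphism off the $C_i$, and that it immerses each $C_i$. The other four sign changes act freely on $C_i$. So the images $\Phi(C_i)$ are disjoint embedded surfaces. Each lies in an equatorial 3-sphere and is therefore orientable. Hence their components are tori.

*The local form along $C_i$.* Near a point of $C_i$, the implicit function theorem expresses the coordinates $x_j,y_j$ with $j\ne i$ as smooth functions of two parameters along $C_i$ and of $p=x_i^2$ and $q=y_i^2$. Let $\Psi$ be the corresponding four components of $\Phi$, as a function of these four variables. Since $|\Psi|^2=1-5pq$, the derivative $d\Psi$ at $p=q=0$ takes values in $TS^3$.

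For a vector in $\ker d\Psi$, orthogonality now gives
$$\dot p\,\dot q=4\sum_{j\ne i}(\xi_jy_j)^2 .$$
If the right side vanishes, the preceding argument shows that the vector is zero. So $\ker d\Psi$ is a line, spanned by a vector with $\dot p\dot q>0$. Therefore the component of $d\Psi$ normal to $\Phi(C_i)$ in $S^3$ is, up to sign, $a\dot p-a'\dot q$ with $a,a'>0$.

The normal quadratic part of $\Phi$ is thus $(ax_i^2-a'y_i^2,\ \sqrt5\,x_iy_i)$. Put $z=\sqrt a\,x_i+\sqrt{-1}\sqrt{a'}\,y_i$ and rescale the second normal coordinate in the target. These choices are invariant under the other four sign changes.

Use the lift of the target's tubular projection as the tubular projection in the source. Then $\Phi$ has the form
$$(w,z)\mapsto(\Phi(w),\,z^2+O(|z|^3)).$$
Remove the error term by a cutoff in a thin tube. The normal derivative remains $2z+O(|z|^2)$, so no critical points are created. With a suitable orientation, $\Phi$ is now a branched immersion of degree 32.

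**Step 3: raising the degree.** Choose a primitive class in $H^1(\Sigma_m;\mathbb Z)$ that is non-zero on each of the twenty circles of Step 1. Let $N$ be a positive multiple of $k$ times the product of all these values, for both $m$.

Let $Z$ be the product of the corresponding $N$-fold cyclic covers. Both factors have genus $4N+1$, and $Z\to S^4$ has degree $32N^2$.

A circle on which the class has value $\ell$ has $|\ell|$ lifts, each of degree $N/|\ell|$. So the number $b$ of ramification tori of $Z\to S^4$ is independent of $N$. Each covers its image with degree divisible by $k$.

**Step 4: achieving type $k$.** For each ramification torus $C$, factor its covering map $\pi$ as $C\to C'\to\pi(C)$, where the first map has degree $k$. This is possible because the deck group is abelian.

Choose a smooth function $h\colon C'\to\mathbb C$ that is injective on every fibre of the second map. In coordinates where that map is $(u,v)\mapsto(u^r,v^s)$ on $S^1\times S^1$, the function $u+\eta v$ works for small $\eta>0$. Add constants so that the functions for different $C$ have disjoint ranges.

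Near $C$, replace $(\pi(w),z^2)$ by
$$(\pi(w),\ z^2+\varepsilon\chi(|z|)h(w)),$$
where $\chi$ is a cutoff equal to one near zero. For small $\varepsilon$, the ramification surface is unchanged. Its image now consists of $b$ disjoint embedded tori, each covered $k$ times. ∎

## 8. Proof of Theorem 1

### Adding necks

Start with the cover of Lemma 9. Choose $Z\to S^4$ from Proposition 10, of large degree $d$, and make three modifications away from $B_2$.

1. Add trivial sheets until the degree is $d$.
2. In a small ball disjoint from the branch set, fix a set $\Omega_0$ of $2k+3$ sheets. Insert one gate for each $k$-involution of $\Omega_0$.
3. Choose two further small balls $D_0$ and $D$ disjoint from the branch set. Over each, replace the $d$ trivial sheets by the restriction of $Z\to S^4$ to the complement of a small ball missing its branch set.

We get a cover of type $k$ with embedded branch set $F$. Its total space is built from $X_J^\circ\sqcup Z\sqcup Z$. The $d$ lifts of $\partial D$ are necks.

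Let $c$ be the number of components of $F$, and let $g_0$ be the sum of their genera. *Neither $c$ nor $g_0$ depends on $d$.*

Fix $g\ge g_0$ and put $r=c-1+g-g_0$. Take $d$ large enough that $d\ge6kr$.

### Monodromy

Let $\Omega$ be the set of sheets over $\partial D$. Let $H\le\operatorname{Sym}(\Omega)$ be the monodromy group over $B^4\setminus(F\cup B_2\cup\operatorname{int}D)$.

The group $H$ is generated by the monodromies of meridians, which are $k$-involutions. It is transitive, because the cover over $D_0$ is connected. Identify $\Omega_0$ with a subset of $\Omega$ along a path. The $k$-involutions of $\Omega_0$ generate a non-trivial normal subgroup of $\operatorname{Sym}(\Omega_0)$, so $H$ contains $\operatorname{Alt}(\Omega_0)$.

We claim that $H$ is primitive. In a non-trivial block system, some generator moves a block. That generator moves only $2k$ points, so blocks have size at most $k$. A 3-cycle cannot move a block of size at least two, so its support lies in one block. Thus $\Omega_0$ lies in one block, which is impossible.

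By Jordan's theorem, a primitive group containing a 3-cycle contains the alternating group. So $H$ is $2k$-transitive.

The monodromy group over $D\setminus F$ is also transitive. It therefore contains an element $\rho$ without fixed points, since its elements have on average one fixed point. Taking alternate points in the cycles of $\rho$ gives a set $\Omega_1\subset\Omega$ with
$$\Omega_1\cap\rho\,\Omega_1=\emptyset,\qquad|\Omega_1|\ge d/3\ge2kr.$$

### Connecting the branch set

We now add $r$ tubes of kind (a). Of these, $c-1$ connect the components of $F$, and $g-g_0$ add genus. Assign to each tube a tuple $(x_1,y_1,\dots,x_k,y_k)$ of distinct elements of $\Omega_1$, using disjoint tuples for different tubes. Construct its core arc in three parts.

- Go from its starting point on $F$ to $\partial D$, outside $B_2\cup D$, so that the pairs at the starting point arrive as $\{x_i,y_i\}$. This is possible because $H$ is $2k$-transitive.
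- Follow a path in $D\setminus F$ with monodromy $\rho$.
- Go from $\partial D$ to its end point on $F$, outside $B_2\cup D$, so that the pairs $\{\rho x_i,\rho y_i\}$ arrive as the pairs at the end point. This again uses $2k$-transitivity.

By general position, the arcs are embedded and disjoint. They are matched by construction. The circle belonging to $\{x_i,y_i\}$ crosses the neck indexed by $x_i$ exactly once, and no other circle crosses that neck.

Apply Lemma 8. For every $J$, we obtain a connected oriented genus $g$ surface $F_J\subset B^4$ with boundary $L$. It has a branched cover $U_J$ of degree $d$ that is built from $X_J^\circ\sqcup Z\sqcup Z$. This cover is connected, because $H$ is transitive.

The surfaces $F_J$ agree outside $B_2$, and $F_J\cap B_2=S_J$. By Lemma 3, they are all topologically isotopic rel boundary.

### Distinguishing the surfaces

For a compact connected oriented 4-manifold $U$, let $\Gamma(U)$ be the least non-negative integer such that $H_2(U;\mathbb Q)$ is spanned by closed connected oriented embedded surfaces of non-negative square and genus at most $\Gamma(U)$. Put $\Gamma(U)=0$ if there is no such integer. Such an integer exists whenever $U$ has a class of positive square, because the classes of positive square then span.

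Let $J$ be a non-trivial fibred knot. The manifold $U_J$ has a class of positive square, coming from $Z$. It also contains the tori $T_j$ and the surface $\Theta_1'$ of Proposition 5, and $\Theta_1'\cdot\sum_jT_j=1$. So every spanning set as above includes a surface $C$ with $C\cdot\sum_jT_j\ne0$.

Since $U_J$ is connected and built from $X_J^\circ\sqcup Z\sqcup Z$, it embeds in $X_J\#Z\#Z\#m(S^1\times S^3)$ for some $m$. Surger the $m$ core circles, chosen disjoint from $C$ and the $T_j$. This places $C$ in $X_J\#Z\#Z$ with the same genus and the same intersection numbers. Proposition 5 gives
$$\Gamma(U_J)>2g(J).$$

For a properly embedded surface $F\subset B^4$, let $\Gamma_d(F)$ be the maximum of $\Gamma(U)$ over all connected degree $d$ covers $U$ of $B^4$ branched along $F$, with either orientation. Such a cover is determined by its monodromy, and $\pi_1(B^4\setminus F)$ is finitely generated. So there are only finitely many such covers. Hence $\Gamma_d(F)$ is finite and depends only on the diffeomorphism type of the pair $(B^4,F)$.

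The degree $d$ was chosen independently of $J$. For the torus knots $J=T(2,2j+1)$ we have $\Gamma_d(F_J)>2j$. So there is an infinite sequence of these knots along which $\Gamma_d(F_J)$ is strictly increasing. The corresponding pairs $(B^4,F_J)$ are pairwise non-diffeomorphic. This proves Theorem 1. ∎
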